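\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\renewcommand{\qedsymbol}{$\spadesuit$}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\head}[1]{\medskip\noindent{\bf #1:}}
\title{Open Sets of Unbounded Orbits\\ in Polygonal Outer Billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study outer billiards on the hexagons obtained by inserting a rectangle into a kite. When the three lengths defining the hexagon are rationally independent, we prove that the unbounded orbits fill an open set, up to countably many lines. For some of these hexagons, arbitrarily close to a square, they fill more than $60$ percent of the plane. These appear to be the first polygons whose unbounded orbits are known to have positive area.
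\end{abstract}

\section{Introduction}

Let $H$ be a convex polygon and let $z$ be a point outside it. The outer billiards map $T$ reflects $z$ in the vertex where a support line from $z$ touches $H$, the side being fixed once and for all. The orbit of $z$ is defined unless $z$ lies on a certain countable union of lines. Moser [{\bf M}] promoted this system as a toy model for the stability of planetary motion, and the Moser--Neumann question asks whether an orbit can be unbounded.

All orbits are bounded for quasirational polygons [{\bf VS}], [{\bf Ko}], [{\bf GS}] and for trapezoids [{\bf G}], [{\bf L}]. Schwartz [{\bf S1}] proved that every irrational kite has unbounded orbits, and his plaid model [{\bf S4}], [{\bf S5}] gives a second view of them. These orbits are very rare. They lie on a countable family of lines, and even there they have length zero. For the Penrose kite, the union of all the unbounded orbits has Hausdorff dimension $1$ [{\bf S2}]. Among curved shapes, the half-disk has an open set of escaping orbits [{\bf DF}], and Sorrentino [{\bf So}] has recently found escaping orbits for strictly convex $C^1$ shapes.

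This leaves open whether a polygon can be unstable with positive probability. We show that it can. For $a,b,c>0$ let $H(a,b,c)$ be the hexagon with vertices
\[
(0,0),\qquad (b,\pm1),\qquad (a+b,\pm1),\qquad (a+b+c,0).
\]
The limiting case $a=0$ is a kite.

\begin{theorem}[Open Set]
Suppose that $a,b,c$ are linearly independent over $\Q$. Then outside every disk there is a nonempty open set in which each point, apart from those on a countable union of lines, has an orbit around $H(a,b,c)$ that is unbounded in both time directions.
\end{theorem}

The hypothesis holds for almost every parameter, and for instance for $(1,\sqrt2,\sqrt3)$. The next result says that instability can be more likely than not. The shape $H(0,1,1)$ is a square, for which every orbit is periodic.

\begin{theorem}[Majority]
There is an open set of parameters, with $(0,1,1)$ in its closure, in which almost every parameter has the following property. If $W$ is the union of the orbits that are unbounded in both directions, and $\Delta_\rho$ is the disk of radius $\rho$ about the origin, then
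\[
\liminf_{\rho\to\infty}\ \frac{{\rm area}(W\cap\Delta_\rho)}{{\rm area}(\Delta_\rho)}>\frac35.
\]
\end{theorem}

In contrast with the half-disk, almost none of these orbits tend to infinity.

\begin{theorem}[Recurrence]
For all $a,b,c>0$, almost every orbit returns to some bounded set infinitely often in both time directions.
\end{theorem}

Thus Moser's model has a set of positive measure of what celestial mechanics calls oscillatory motions. We also show that all orbits are bounded when $b=c$. Such a hexagon is not quasirational if $a/c$ is irrational, so irrationality alone is not enough for the Open Set Theorem. Our results concern this family of hexagons. We do not decide whether a typical $n$-gon has unbounded orbits.

The proofs use no computer calculations and no renormalization. We start from the description of outer billiards by strips which underlies the pinwheel map [{\bf S3}]; compare also [{\bf B}]. As in [{\bf G}] and [{\bf S1}], invariant families of horizontal lines then give infinite interval exchange maps. Following Keane's approach to minimality [{\bf Ke}], we study the orbit segments which join two discontinuities. The new point is that, when $a,b,c$ are independent, such a segment forces certain sums of nonnegative terms to vanish. This leaves too few segments to fence in the orbits.

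The paper is organized as follows.
\begin{itemize}
\item In \S2 we compute the interval exchange map.
\item In \S3 we deduce the Open Set Theorem from two results, the Length Lemma and the Short Connection Lemma.
\item In \S4 we prove the Length Lemma.
\item In \S5 we compare two circle rotations and prove the Short Connection Lemma.
\item In \S6 we prove the Majority Theorem.
\item In \S7 we prove the Recurrence Theorem and treat the case $b=c$.
\end{itemize}

\section{The Interval Exchange Description}

\subsection{Basic Definitions}

A half-turn interchanges the roles of $b$ and $c$, so we assume that $b\ge c$. Put
\[
d=b-c,\qquad \ell=a+b+c,\qquad w=a+2b=\ell+d.
\]
We name the vertices
\begin{gather*}
B=(0,0),\qquad A=(b,1),\qquad C=(b,-1),\\
D=(\ell,0),\qquad A'=(a+b,1),\qquad C'=(a+b,-1).
\end{gather*}

\head{The Rotating Strip}
For $\lambda$ in the circle $\R\cup\{\infty\}$, let $S_\lambda$ be the narrowest closed strip which contains $H$ and is bounded by level lines of $x+\lambda y$. When $\lambda=\infty$ we use level lines of $y$. Five of these strips are parallel to edges:
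\[
S_{\pm c}=\{0\le x\pm cy\le\ell\},\quad
S_{\pm b}=\{0\le x\pm by\le w\},\quad
S_\infty=\{|y|\le1\}.
\]
An orbit is {\it regular} if it is defined and misses the boundaries of these five strips. Every point off a countable union of lines has a regular orbit.

For $z\notin H$, the set of $\lambda$ with $z\in S_\lambda$ is an arc, whose ends correspond to the two support lines through $z$. We orient $T$ so that it uses the terminal end. (The other convention gives $T^{-1}$.) The arc of $T(z)$ then begins where the arc of $z$ ends. Since $|T^k(z)|=O(|k|)$, the angular sizes of these arcs have a divergent sum in each time direction. So, as $\lambda$ runs repeatedly around the circle, we can follow the entire orbit by a point $z(\lambda)\in S_\lambda$. This point stays still until it meets the boundary of the strip, and then it is reflected.

Between consecutive edge directions only two vertices are used:
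\[
\begin{array}{c|c|c|c|c}
(c,b)&(b,\infty)&(-\infty,-b)&(-b,-c)&(-c,c)\\ \hline
B,A'&C,A'&A,C'&B,C'&B,D
\end{array}
\]
The strip at the end of each interval is a fundamental domain for the dihedral group generated by the two reflections. Therefore, to carry a regular orbit across the interval, we apply the unique group element which puts the point in that strip.

\head{Coordinates}
The distance $s$ from $y$ to $2\Z$ is constant along orbits. Fix $s\in(0,1)$. Exactly one of the points $\pm z$ has second coordinate of the form $s+2n$ with $n\in\Z$. Call this point $\hat z=(\hat x,\hat y)$. To a point $z$ in the interior of $S_c$ we assign the coordinates $(v,n)$, where $v=\hat x+c\hat y$. They determine $z$, and they lie in
\[
X=(-\ell,\ell]\times\Z.
\]
We view $X$ as a union of circles $\R/2\ell\Z$, and we call $|n|$ the {\it height} of $(v,n)$.

\head{The Map}
Let
\[
I=(-\ell,-\ell+2cs),\qquad J=(0,2bs)+2w\Z,\qquad \xi(v,n)=v+d(s+2n).
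\]
Each point $(v,n)\in X$ has three digits $i,j,k\in\{0,1\}$.
\begin{itemize}
\item $j=1$ if and only if $\xi\in J$.
\item $k$ is chosen so that $v^+=v-2dj+2\ell k$ lies in $(-\ell,\ell]$.
\item $i=1$ if and only if $v^+\in I$.
\end{itemize}
Note that $k\le j$. Also, $i+k$ equals $1$ if $v-2dj<-\ell+2cs$ and $0$ otherwise. Put $f=i+j+k\in\{0,1,2\}$ and define $F(v,n)=(v',n')$ by
\begin{equation}\label{F}
n'=-n-f,\qquad v'\equiv v^++4cn'\pmod{2\ell}.
\end{equation}

We can factor $F$ into three bijections. Identify $X$, as a set, with the quotient of $\R\times\Z$ by the vector $(2\ell,1)$, and let $\sigma$ be translation by $(-2d,1)$. This map preserves $\xi$ mod $2w$. First apply $\sigma$ to the points with $\xi\in J$; this takes $(v,n)$ to $(v^+,n+j+k)$. Next add $1$ to $n$ at the points with $v\in I$. Finally apply the involution $(v,n)\mapsto(v-4cn,-n)$. Hence $F$ is a length-preserving bijection of $X$.

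The {\it singular set} $\Sigma$ is the union of the four sets
\begin{align*}
\Sigma_1&=\{v=\ell\},&\Sigma_2&=\{v^+=-\ell+2cs\},\\
\Sigma_3&=\{\xi\equiv0\bmod 2w\},&\Sigma_4&=\{\xi\equiv2bs\bmod 2w\}.
\end{align*}
Off $\Sigma$, the function $f$ is locally constant and $F$ is locally a translation.

\subsection{The Return Lemma}

\begin{lemma}[Return]
Suppose that a regular orbit has coordinates $p\in X$ when $\lambda=c$. Then $p\notin\Sigma$, and after one circuit of $\lambda$ the orbit has coordinates $F(p)$.
\end{lemma}

\begin{proof}
Let $p=(v,n)$. The function $x+by$ takes the value $\xi=\xi(v,n)$ at $\hat z(c)$.

{\it From $c$ to $b$.} The point $\hat z$ changes by a multiple of $2A'$. In the coordinates $(x+by,n)$ it becomes
\[
(\xi_1,n_1)=(\xi-2wm,\,n-m),\qquad |\xi_1|<w,
\]
for some integer $m$. We have $j=1$ exactly when $0<\xi_1<2bs$.

{\it From $b$ through $\infty$ to $-b$.} Write $z(b)=(x,y)$ with $y=\epsilon s+2N$ and $\epsilon=\pm1$. Thus $x+by=\epsilon\xi_1$ and $N=\epsilon n_1$. The segments $CA'$ and $AC'$ share the midpoint $Z=(w/2,0)$, and $A'-C=(a,2)$, $C'-A=(a,-2)$. Hence
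\begin{align*}
z(\infty)-Z&=(-1)^N\big(z(b)-Z-N(a,2)\big),\\
z(-b)-Z&=(-1)^e\big(z(b)-Z-N(a,2)+(N+e)(a,-2)\big)
\end{align*}
for some integer $e$. The values of $x-by$ and of $y$ at $z(-b)$ are therefore
\[
\frac w2+(-1)^e\Big(\epsilon(\xi_1-2bs)+ew-\frac w2\Big)
\qquad\mbox{and}\qquad (-1)^e(\epsilon s-2N-2e).
\]
The first value must lie in $(0,w)$, and this determines $e$. The table lists the cases. Its last column gives $\hat z(-b)$ in the coordinates $(x-by,n)$.
\[
\begin{array}{c|r|r|l}
\xi_1&\epsilon&e&\hat z(-b)\\ \hline
(2bs,w)&1&0&(\xi_1-2bs,\,-n_1)\\
(0,2bs)&1&1&(\xi_1-2bs,\,-n_1-1)\\
(2bs-w,0)&-1&0&(\xi_1-2bs,\,-n_1)\\
(-w,2bs-w)&-1&-1&(\xi_1-2bs+2w,\,-n_1-1)
\end{array}
\]
In these coordinates, translation by $2C'$ adds $(2w,-1)$. So in every case $\hat z(-b)$ is congruent to $(\xi-2bs,\,-n-j)$ modulo $2C'$.

{\it From $-b$ to $-c$.} The point $\hat z$ changes by a multiple of $2C'$. In the coordinates $(x-cy,n)$, the point just found is $(v-2dj-2cs,\,-n-j)$, and translation by $2C'$ adds $(2\ell,-1)$. After $i+k$ such translations we reach $(v^+-2cs+2\ell i,\,n')$. Its first coordinate lies in $[-\ell,\ell)$, so this is $\hat z(-c)$.

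{\it From $-c$ to $c$.} Passing from $x-cy$ to $x+cy$ adds $2c(s+2n')$, and $\hat z$ changes by a multiple of $2D=(2\ell,0)$. This gives Equation~\ref{F}.

The same formulas show that if $p$ were in $\Sigma_1$, $\Sigma_2$, $\Sigma_3$ or $\Sigma_4$, then the orbit would meet the boundary of $S_c$, $S_{-c}$, $S_b$ or $S_{-b}$ respectively.
\end{proof}

In particular, if the $F$-orbit has unbounded height in some time direction, then the $T$-orbit is unbounded in that direction.

\subsection{The Singular Chains}

From here through \S6 we assume that $a,b,c$ are linearly independent over $\Q$. The same then holds for $\ell,c,d$. Let $\Lambda$ be their rational span. We call $s$ {\it admissible} if none of $bs$, $cs$, $(b\pm c)s$ lies in $\Lambda$. This excludes countably many values, and we assume that $s$ is admissible.

The $v$-coordinates of $\Sigma_1,\dots,\Sigma_4$ lie in the cosets
\begin{equation}\label{cosets}
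\Lambda,\qquad 2cs+\Lambda,\qquad -ds+\Lambda,\qquad (b+c)s+\Lambda.
\end{equation}
These cosets are distinct, and $F$ preserves $v$ mod $\Lambda$. So an orbit meets at most one of the sets $\Sigma_\tau$.

The {\it outer side} of a point of $\Sigma_\tau$ is its left side when $\tau=1,3$ and its right side when $\tau=2,4$. The other side is the {\it inner side}. On a small closed one-sided neighborhood on the outer side, $f$ is constant and $F$ is a translation.

\begin{lemma}[Chain]
Each $\Sigma_\tau$ can be listed as $\{\zeta_m\}_{m\in\Z}$, with $n(\zeta_m)$ nondecreasing and tending to $\pm\infty$, so that the limit of $F$ at $\zeta_m$ from the inner side is $F(\zeta_{m+1})$.
\end{lemma}

\begin{proof}
Each of $\Sigma_3$ and $\Sigma_4$ is a single $\sigma$-orbit, and we take $\zeta_{m+1}=\sigma(\zeta_m)$. The first factor of $F$ fixes $\zeta_m$ and acts as $\sigma$ on its inner side. The other two factors are continuous at these points.

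For $\Sigma_2$, let $\zeta_m$ be the preimage of $(-\ell+2cs,m)$ under the first factor, so that $n(\zeta_m)\in\{m-1,m\}$. The same argument applies, using the second factor.

For $\Sigma_1$, let $\zeta_m=(\ell,m)$. On the inner side $v$ is slightly larger than $-\ell$, and $i+k=1$. At $\zeta_{m+1}$ we have $i+k=0$. The digit $j$ is the same in both places because $\xi(\ell,m+1)-\xi(-\ell,m)=2w$. Now apply Equation~\ref{F}.
\end{proof}

\section{The Main Argument}

\subsection{Quiet Points and Connections}

We write $p_t=(v_t,n_t)$ for an $F$-orbit, and $i_t,j_t,k_t,f_t$ for its digits. Equation~\ref{F} gives $n_t+n_{t+1}=-f_t$. It also gives the following relations, where the congruences are mod $2\ell$:
\begin{gather}
v_L-v_0\equiv4c\sum_{t=1}^{L}n_t-2d\sum_{t=0}^{L-1}j_t,\label{sum}\\
v_{t+2}\equiv v_t-4cf_{t+1}-2d(j_t+j_{t+1}),\qquad n_{t+2}=n_t+f_t-f_{t+1}.\label{two}
\end{gather}
In particular, $v_{t+2}=v_t^+$ whenever $f_{t+1}=0$.

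A time $t$ is {\it active} if $f_t>0$. A point $p$ is {\it quiet} if $f(p)=f(F(p))=0$. In this case $F^2(p)=p$, and the whole orbit is quiet. So, on any other orbit, at least one of every two consecutive times is active.

\begin{lemma}\label{periodic}
Every periodic point of $F$ is quiet.
\end{lemma}

\begin{proof}
Let $L$ be an even period. By independence, Equation~\ref{sum} gives $\sum n_t=0$, where the sum is over one period. Hence $\sum f_t=-2\sum n_t=0$.
\end{proof}

A {\it connection} of length $L\ge1$ is an orbit segment $p_0,\dots,p_L$ which is not quiet and has both ends in $\Sigma$. The two ends lie in the same set $\Sigma_\tau$, and we call $\tau$ the {\it type}. The next two results are proved in \S4 and \S5.

\begin{lemma}[Length]
The points of a connection of length $L$ have height at most $2L$. Conversely, for each $s_0>0$ there is a constant $C_0$ with the following property. If $s\ge s_0$, then a connection of type $3$ or $4$ which contains a point of height $h$ has length at most $C_0(h+1)$.
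\end{lemma}

\begin{lemma}[Short Connection]
There are a nontrivial compact interval $\Omega\subset(0,1)$ and a constant $L_0$ such that, for $s\in\Omega$, every connection of type $1$ or $2$ has length at most $L_0$.
\end{lemma}

\subsection{Traps}

A {\it trap} is a finite union $K\subset X$ of closed arcs of positive length, such that $F(K)$ differs from $K$ in only finitely many points and $K$ contains no arc of quiet points.

\begin{lemma}\label{bounded}
Suppose that the orbit of $p$ misses $\Sigma$, is not quiet, and is bounded in one time direction. Then $p$ lies in a trap.
\end{lemma}

\begin{proof}
We use the classical decomposition of a right-continuous exchange of finitely many intervals [{\bf KH}, \S14.5]. Its domain splits into finitely many invariant sets, each a finite union of half-open intervals. On each of these sets, either all points are periodic or all forward and backward orbits are dense.

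Suppose the half-orbit has height at most $h$. Let $X'$ be the part of $X$ of height at most $h+2$. Redefine $F$ on the intervals which it carries out of $X'$, so as to get a finite interval exchange of $X'$. Nothing changes at heights up to $h$. By Lemma~\ref{periodic}, $p$ is not periodic. So the closure of its half-orbit is a finite union of arcs, invariant up to finitely many points. It contains no quiet arc, because a non-quiet orbit is dense in it.
\end{proof}

\begin{lemma}\label{boundary}
Each boundary point of a trap is quiet or lies on a connection.
\end{lemma}

\begin{proof}
For $p\notin\Sigma$ we have $p\in\partial K$ if and only if $F(p)\in\partial K$. The set $\partial K$ is finite. So the orbit of a non-periodic boundary point meets $\Sigma$ at a nonnegative time and also at a negative time.
\end{proof}

\begin{lemma}[Trap]
Suppose that all connections of type $\tau$ have length at most $L$. Then no trap contains a point of $\Sigma_\tau$ of height greater than $2L+2$.
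\end{lemma}

\begin{proof}
Let $K$ be a trap. We work with the points whose $v$-coordinate lies in the coset of $\Sigma_\tau$, and we use the words outer and inner for their two sides just as for $\Sigma_\tau$. Put $\chi(p)=1$ if $K$ contains an outer one-sided neighborhood of $p$, and $\chi(p)=0$ otherwise. Define $\chi^*$ in the same way for the inner side. By invariance and the Chain Lemma,
\[
\chi(F(p))=\chi(p),\qquad
\chi^*(F(p))=\chi^*(p)\ \mbox{ for }p\notin\Sigma_\tau,\qquad
\chi^*(F(\zeta_m))=\chi^*(\zeta_{m-1}).
\]

Let $\zeta_m$ have height greater than $2L+2$. We claim that
\[
\chi^*(F(\zeta_m))=\chi^*(\zeta_m).
\]
Suppose first that $\zeta_m$ is not quiet. Both $\zeta_m$ and $F(\zeta_m)$ are too high to lie on a connection of type $\tau$. By Lemma~\ref{boundary} we have $\chi=\chi^*$ at both points, and the claim follows. Suppose next that $\zeta_m=(v,n)$ is quiet. Then $F(\zeta_m)=(v-4cn,-n)$ with $n\ne0$. This point is not in $\Sigma_\tau$, because $v$-coordinates in $\Sigma_\tau$ differ by elements of $2d\Z+2\ell\Z$. Since $F^2(\zeta_m)=\zeta_m$, the claim follows again.

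Thus $\chi^*(\zeta_{m-1})=\chi^*(\zeta_m)$ along both tails of the chain. Since $K$ is compact, $\chi^*(\zeta_m)=0$ there. If $\zeta_m$ is not quiet, then $\chi(\zeta_m)=\chi^*(\zeta_m)=0$. If it is quiet, then so are the nearby points on its outer side, and again $\chi(\zeta_m)=0$. Hence $\zeta_m\notin K$.
\end{proof}

\subsection{Proof of the Open Set Theorem}

Take $\Omega$ and $L_0$ from the Short Connection Lemma. Fix an integer $m>2L_0+2$, and let $s\in\Omega$ be admissible.

No connection of type $1$ or $2$ reaches the circle $n=m$. By the Length Lemma, the connections of type $3$ or $4$ which reach it have lengths and heights bounded independently of $s$. So there is a finite set $\Phi\subset\Lambda$, independent of $s$, such that all their points satisfy
\[
v\in\{-ds,\ (b+c)s\}+\Phi.
\]
Fix an admissible $s_1$ in the interior of $\Omega$. When $s=s_1$, none of these numbers equals $-\ell$, because the cosets (\ref{cosets}) are distinct. Hence there is some $\varepsilon>0$ such that, for all admissible $s$ with $|s-s_1|<\varepsilon$, the arc
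\[
E=(-\ell,-\ell+\varepsilon)\times\{m\}
\]
meets no connection. If $\varepsilon$ is small then $i+k=1$ on $E$, so $E$ has no quiet points.

Let $K$ be a trap. By Lemma~\ref{boundary}, the arc $E$ misses $\partial K$. By the Trap Lemma, its endpoint $(\ell,m)\in\Sigma_1$ is not in $K$. Therefore $E$ misses $K$. By Lemma~\ref{bounded}, every point of $E$ whose orbit misses $\Sigma$ is unbounded in both directions.

In the plane, these arcs come from the open parallelogram
\[
\ell-\varepsilon<x+cy<\ell,\qquad |y+2m+s_1|<\varepsilon.
\]
Off a countable union of lines, its points have regular orbits and admissible $s$. The Return Lemma shows that these orbits are unbounded in both directions. Since $m$ can be as large as we like, the theorem follows. \qed

\section{The Structure of Connections}

\subsection{Parity}

In this section, sums of digits run over the times $0,\dots,L-1$.

\begin{lemma}[Parity]
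Let $p_0,\dots,p_L$ be a connection. Then $L$ is odd, and for $0\le t\le L$,
\begin{equation}\label{height}
|n_t|=\sum_{u<t,\ u\ {\rm odd}}f_u+\sum_{u\ge t,\ u\ {\rm even}}f_u.
\end{equation}
If the type is $1$ or $2$, then $j_t=0$ for $0<t<L$. If the type is $3$ or $4$, then
\begin{equation}\label{balance}
\sum\big(\ell(i_t+k_t)-dj_t\big)<\ell.
\end{equation}
\end{lemma}

\begin{proof}
For every type we have $v_L-v_0\in2d\Z+2\ell\Z$. By Equation~\ref{sum} and independence, there is an integer $q$ such that
\begin{equation}\label{zero}
n_1+\dots+n_L=0,\qquad v_L-v_0=2\ell q-2d\sum j_t.
\end{equation}
For type $1$ we have $v_L=v_0$, so $j_0=\dots=j_{L-1}=0$. For type $2$ we have $v_L^+=v_0^+$, so $j_1=\dots=j_L=0$. For types $3$ and $4$ we have $\xi(p_L)-\xi(p_0)\in2(\ell+d)\Z$, and comparing coefficients gives
\begin{equation}\label{q}
q=n_L-n_0-\sum j_t.
\end{equation}

Suppose that $L$ is even. Grouping $n_1+\dots+n_L$ in pairs, we see that $f_t=0$ for all odd $t<L$. Hence $v_{t+2}=v_t^+$ for even $t<L$. It follows that $q=\sum k_t$ and $n_L-n_0=\sum f_t$. We check that $f_0=0$.
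\begin{itemize}
\item For type $1$, we have $j_0=0$ and $v_0=\ell\notin I$.
\item For type $2$, we have $i_0=0$, so $p_2=(v_0^+,n_0+j_0+k_0)$. This point has the same $\xi$ as $p_0$, mod $2w$. Hence $j_0=j_2=0$.
\item For types $3$ and $4$, we have $j_0=0$. Equation~\ref{q} gives $q=\sum(i_t+k_t)$, and so $i_0=0$.
\end{itemize}
Thus $f_0=f_1=0$ and $p_0$ is quiet. This is a contradiction.

So $L$ is odd. Grouping $n_0+\dots+n_L$ in pairs, we see that $-n_0$ is the sum of the $f_u$ with $u$ even. The recurrence $n_{t+1}=-n_t-f_t$ now shows that $(-1)^{t+1}n_t$ equals the right side of Equation~\ref{height}. In particular, $n_L-n_0=\sum f_t$. For types $3$ and $4$ this gives $q=\sum(i_t+k_t)$, and (\ref{balance}) follows from (\ref{zero}) because $v_L-v_0<2\ell$.
\end{proof}

\subsection{Proof of the Length Lemma}

The first statement follows from Equation~\ref{height} and the bound $f\le2$.

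Now take a connection of type $3$ or $4$ with $|n_t|=h$. At least $(L-1)/2$ of the times $0,\dots,L-1$ are active, and successive active times differ by $1$ or $2$. Cut the list of active times wherever the difference is $1$, and call the pieces {\it runs}.

Each cut is a pair $u,u+1$ of active times. Unless $u+1=t$, one member of the pair contributes to Equation~\ref{height}. At most $h$ times contribute, and each belongs to at most two pairs. So there are at most $2h+2$ runs.

Within a run we have $v_{u+2}=v_u^+$. The terms $\ell k_u-dj_u=(v_u^+-v_u)/2$ therefore telescope, and their sum over the run exceeds $-\ell$.

Choose $M$ so that any $M$ consecutive points in an orbit of the irrational rotation $v\mapsto v-2d$ of $\R/2\ell\Z$ include a point of $I$. One value of $M$ works for all $s\ge s_0$. If $i=0$ at $M$ successive times of a run, then $j=1$ at those times, and the values of $v^+$ are $M$ consecutive points of the rotation outside $I$. This is impossible. So the sum of $i$ over a run with $r$ members exceeds $r/M-1$.

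Adding over the runs and using (\ref{balance}), we get
\[
\frac{L-1}{2M}-2(2h+2)<1.
\]
This is the bound we wanted. \qed

\section{Two Circle Rotations}

\subsection{Comparing Gaps}

For irrational $\alpha$, let $G_\alpha(N)$ be the length of the longest gap left in $\R/\Z$ by $N$ consecutive multiples of $\alpha$. Kan and Moshchevitin [{\bf KM}] compared the shortest gaps of two rotations. We need a statement in the same spirit about the longest gaps.

\begin{lemma}\label{gaps}
Let $\alpha,\beta$ be irrational and let $0<\kappa<1$. Then $G_\alpha(N)>\kappa G_\beta(N)$ for infinitely many $N$.
\end{lemma}

\begin{proof}
Let $q'<q$ be large consecutive continued fraction denominators of $\beta$. Let $\eta'$ and $\eta$ be the distances from $q'\beta$ and $q\beta$ to $\Z$. We use the standard facts
\[
q\eta'+q'\eta=1,\qquad G_\beta(q)=\eta+\eta',\qquad G_\beta(q+q')=\eta'.
\]
The last two are cases of the three distance theorem [{\bf S\'os}]. We show that one of $N=q$ and $N=q+q'$ works. Suppose instead that
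\[
G_\alpha(q)\le\kappa(\eta+\eta'),\qquad G_\alpha(q+q')\le\kappa\eta'.
\]
Under rotation by $\alpha$, every point of the arc $Y=[0,\kappa\eta']$ returns to $Y$ within $q+q'$ steps. The points $\alpha,\dots,q\alpha$ leave a gap $(-\mu,\nu)$ around $0$, with $\mu+\nu\le\kappa(\eta+\eta')$. A point $x\in Y$ returns within $q$ steps unless $\kappa\eta'-\nu<x<\mu$. So the points which need more than $q$ steps have total length at most $\kappa\eta$.

The integral over $Y$ of the return time is $1$, by Kac's formula. Hence
\[
1\le q\kappa\eta'+q'\kappa\eta=\kappa,
\]
a contradiction.
\end{proof}

\subsection{Proof of the Short Connection Lemma}

We apply Lemma~\ref{gaps} with
\[
\alpha=\frac{2c}{\ell},\qquad \beta=\frac dw,\qquad \kappa=\frac{cw}{b\ell}.
\]
Here $\kappa<1$ because $b\ell-cw=(b-c)(a+b)$. For a suitable large $N$ we have
\[
\frac wb\,G_\beta(N)<\frac\ell c\,G_\alpha(N)<1.
\]
Let $\Omega$ be a nontrivial compact interval strictly between the first two numbers. For $s\in\Omega$ the following two statements hold.
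\begin{enumerate}
\item Every progression of $N$ terms with difference $2d$ meets $J$. This is because $G_\beta(N)<bs/w$.
\item There is an open arc $U\subset\R/2\ell\Z$ such that $v-4cr\notin I$ whenever $v\in U$ and $0\le r<N$. This is because $G_\alpha(N)>cs/\ell$. The arc chosen for the largest $s\in\Omega$ works for all of $\Omega$.
\end{enumerate}
Choose $M$ so that any $M$ consecutive points in an orbit of $v\mapsto v-4c$ include a point of $U$.

Suppose that a non-quiet orbit has $j_t=0$ for $0\le t\le4M+2N$. In this range $f_t=i_t$, and Equation~\ref{two} reads
\[
v_{t+2}\equiv v_t-4ci_{t+1},\qquad n_{t+2}=n_t+i_t-i_{t+1}.
\]
Among the times $1,\dots,4M$ there are at least $M$ active ones of the same parity. At the times of the other parity, $v$ passes through $M$ consecutive points of the rotation. So $v_u\in U$ for some $u\le4M+1$.

Now $i_u=0$. Since the orbit is not quiet, $i_{u+1}=1$. Hence $v_{u+2}\equiv v_u-4c$, and Statement~2 gives $i_{u+2}=0$. Continuing in this way, we get
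\[
i_{u+2r}=0,\qquad i_{u+2r+1}=1,\qquad 0\le r<N.
\]
Along the $N$ times $u+2r+1$, the coordinate $v$ is constant and $n$ increases in steps of $1$. So $\xi$ increases in steps of $2d$. By Statement~1 we have $j=1$ at one of these times, a contradiction.

By the Parity Lemma, $j$ vanishes at all interior points of a connection of type $1$ or $2$. So we can take $L_0=4M+2N+1$. \qed

\section{The Majority Theorem}

\subsection{A Dichotomy}

When $b$ is near $c$ we can control all four types of connection.

\begin{lemma}[Dichotomy]
Let $a_0,c_0>0$ have irrational ratio, and let $s_0\in(0,1)$. There are a neighborhood of $(a_0,c_0,c_0)$ and a constant $h$ such that the following holds for independent parameters in the neighborhood and admissible $s\ge s_0$. If $p$ has height greater than $h$ and its orbit misses $\Sigma$, then $p$ is either quiet or unbounded in both directions.
\end{lemma}

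\begin{proof}
Let $\ell_0=a_0+2c_0$ and $\alpha_0=2c_0/\ell_0$. Choose $M$ so that $G_{\alpha_0}(M)<c_0s_0/(2\ell_0)$, and put $L_1=4M+2$. We claim that, in a small enough neighborhood, any $L_1$ consecutive points of a non-quiet orbit include one with $j=1$ and one with $i+k=1$.

If not, then $f\le1$ at all these points. Consider $v^+/2\ell$ and $\xi/2w$ as points of $\R/\Z$. By Equation~\ref{two}, each changes from time $t$ to time $t+2$ by $-\alpha_0f_{t+1}+o(1)$. The error tends to $0$ uniformly as the neighborhood shrinks, because $d=w-\ell$ does. As in \S5.2, along one parity class of times both quantities shadow $M$ consecutive points of the rotation by $-\alpha_0$. The arcs corresponding to $I$ and $J$ have lengths $cs/\ell$ and $bs/w$, each at least $c_0s_0/\ell_0-o(1)$. So both arcs are visited, and this proves the claim.

By the Parity Lemma, connections of type $1$ or $2$ have length at most $L_1$. For type $3$ or $4$, (\ref{balance}) gives $\ell\lfloor L/L_1\rfloor-dL<\ell$. Shrink the neighborhood so that $d<\ell/(2L_1)$. Then $L<4L_1$.

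Put $h=8L_1+2$ and let $K$ be a trap. Above height $h$ there are no points of connections, and by the Trap Lemma $K$ has no singular points there. Suppose that $p\in\partial K$ has height greater than $h$. Then $p$ is quiet and nonsingular. Its image lies in $\partial K$ and has the same height, so it is nonsingular too. But then a whole neighborhood of $p$ is quiet, which is impossible for a point of a trap.

So each circle above height $h$ is contained in $K$ or disjoint from $K$. Each circle has a point of $\Sigma_1$, and therefore it is disjoint from $K$. Now apply Lemma~\ref{bounded}.
\end{proof}

\subsection{Counting the Quiet Points}

Assume also that $1$, $2c/\ell$, $d/w$ are independent over $\Q$. This holds for almost every parameter. Let $\tilde v\in(-\ell,\ell]$ be congruent to $v-4cn$, and let $\phi=2dn$. The point $(v,n)$ is quiet exactly when all four of the conditions
\begin{equation}\label{tests}
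v\in I,\qquad \tilde v\in I,\qquad v+ds+\phi\in J,\qquad \tilde v+ds-\phi\in J
\end{equation}
fail. By Weyl's theorem, $(4cn,2dn)$ is equidistributed in $\R/2\ell\Z\times\R/2w\Z$. So the quiet fraction of the $n$th circle has a mean value $Q(s)$, the same for $n\to+\infty$ and $n\to-\infty$. It is the probability that the conditions (\ref{tests}) all fail when $v$, $\tilde v$ and $\phi$ mod $2w$ are independent and uniform. This probability is continuous in $(a,b,c,s)$, even at $a=0$.

At the parameter $(0,1,1)$ we have $\ell=w=2$ and $d=0$. Put $r=s/2$. The four conditions ask that
\[
\frac{v+2}4,\qquad \frac{\tilde v+2}4,\qquad \frac{v+\phi}4,\qquad \frac{\tilde v-\phi}4
\]
lie in $(0,r)$ mod $1$. Any three of these variables are independent and uniform, and the first two have the same sum mod $1$ as the last two. Since $2r<1$, all four conditions hold with probability $2\int_0^ru^2\,du=2r^3/3$. By inclusion and exclusion,
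\[
1-Q(s)=4r-6r^2+\frac{10}3r^3,\qquad
\int_0^1(1-Q(s))\,ds=\frac{29}{48}>\frac35.
\]
Now take $c_0=1$, take $s_0$ small, and take any small irrational $a_0$. On a neighborhood of $(a_0,1,1)$ the Dichotomy Lemma applies and
\begin{equation}\label{mean}
\int_{s_0}^1(1-Q(s))\,ds>\frac35.
\end{equation}

\subsection{Density in the Plane}

Consider the piece of a regular orbit traversed in one circuit of $\lambda$, starting at height $|n|$. In each of the five intervals of \S2.1, the orbit alternates between two arithmetic progressions with fixed opposite differences, running from one strip to the next. So the piece stays within a bounded distance of a fixed centrally symmetric decagon dilated by $|n|$, and it is evenly spaced along each side. The number of its points in $\Delta_\rho$ is therefore
\[
\rho\,g(|n|/\rho)+o(\rho),
\]
uniformly in the piece, where $g$ is a fixed continuous function with compact support. Only heights $O(\rho)$ contribute.

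These pieces partition the exterior of $H$ up to a null set. The map $T$ preserves area, and area in $S_c$ is $dv\,ds$. So the density of an invariant set in $\Delta_\rho$ is, up to $o(1)$, its average fraction of the circles of $X$, weighted by $g(|n|/\rho)$ and integrated over $s$. For a bounded sequence with a mean value, such weighted averages converge to the mean value. By the Dichotomy Lemma and dominated convergence, the lower density of $W$ is at least the integral in (\ref{mean}).

The union of our neighborhoods over all small irrational $a_0$ is the open set required in the Majority Theorem. \qed

\section{Recurrence and the Symmetric Case}

In this section we drop the assumptions of independence and admissibility.

\subsection{Proof of the Recurrence Theorem}

We first check that $f(v,-1)\le1$. Since $\ell>(b+c)s$, the number $\xi(v,-1)$ lies in $(2bs-2w,\,2w)$. So $j=1$ forces $\xi>0$. In that case $v-2d>-ds>-\ell+2cs$, and hence $i+k=0$.

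By Dirichlet's theorem there are integers $q\to\infty$ with $4cq\to0$ mod $2\ell$ and $2dq\to0$ mod $2w$. Let
\[
U_q=\{-q\le n<q\}\cup\{n=q,\ f=0\}.
\]
A point of $U_q$ can leave $U_q$ in one step in just two ways.
\begin{itemize}
\item It is $(v,q-1)$, and $f(v,q-1)=2$.
\item It is $(v,-q)$, and $f(v,-q)=0$, and $f(v+4cq,q)>0$.
\end{itemize}
For almost every $v$, the value $f(v,q-1)$ tends to $f(v,-1)$, and both $f(v,-q)$ and $f(v+4cq,q)$ tend to $f(v,0)$. So the length of the exit set $U_q\setminus F^{-1}(U_q)$ tends to $0$.

The rest is a standard argument. Let $Y$ be a measurable set whose iterates are disjoint. Since $U_q$ has finite length, almost every point of $Y\cap U_q$ eventually reaches the exit set, and different points of $Y$ reach it at different places. So the length of $Y\cap U_q$ is at most that of the exit set, and $Y$ is null. Thus $F$ has no wandering set of positive length, and the Poincar\'e recurrence theorem holds for $F$ and $F^{-1}$. The theorem follows from the Return Lemma and integration over $s$. \qed

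\subsection{The Symmetric Hexagons}

\begin{theorem}
All the outer billiards orbits around $H(a,c,c)$ are bounded.
\end{theorem}

\begin{proof}
If $a/c$ is rational, the hexagon is affinely equivalent to a rational polygon and [{\bf VS}], [{\bf Ko}], [{\bf GS}] apply. So suppose that $2c/\ell$ is irrational.

Every boundary line of our strips now contains an edge. So every defined orbit is regular, and in particular $s\ne1$. If $s=0$, the orbit meets the $x$-axis in every circuit. Reflection in this axis conjugates $T$ to $T^{-1}$, so the orbit is periodic.

Let $s\in(0,1)$. Since $d=0$, we have $f=\gamma(v)$, where $\gamma$ is the indicator function of $I+\ell\Z$. Every orbit has a point with $n\ge0$. For such a point define
\[
N(v,n)=\sum_{r=0}^n\gamma(v-4cr).
\]
Starting from $p_0=(v,n)$, we have $f_0=\gamma(v)$ and $f_1=\gamma(v-4c(n+f_0))$. By Equation~\ref{two} we have $n_2\ge0$, and $N(p_2)$ is the sum of $\gamma(v-4cr)$ over $f_1\le r\le n+f_0$. Hence
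\[
N(p_2)-N(p_0)=f_0f_1-f_1f_0=0.
\]
Since $N(v,n)\to\infty$ uniformly in $v$ as $n\to\infty$, the orbit is bounded.
\end{proof}

\section{References}

\begingroup
\setlength{\parindent}{0pt}
\setlength{\parskip}{6pt}

[{\bf B}] P. Boyland, {\it Dual billiards, twist maps and impact oscillators}, Nonlinearity {\bf 9} (1996), 1411--1438.

[{\bf DF}] D. Dolgopyat and B. Fayad, {\it Unbounded orbits for semicircular outer billiard}, Ann. Henri Poincar\'e {\bf 10} (2009), 357--375.

[{\bf G}] D. Genin, {\it Research announcement: boundedness of orbits for trapezoidal outer billiards}, Electron. Res. Announc. Math. Sci. {\bf 15} (2008), 71--78.

[{\bf GS}] E. Gutkin and N. Sim\'anyi, {\it Dual polygonal billiards and necklace dynamics}, Comm. Math. Phys. {\bf 143} (1992), 431--449.

[{\bf Ke}] M. Keane, {\it Interval exchange transformations}, Math. Z. {\bf 141} (1975), 25--31.

[{\bf KH}] A. Katok and B. Hasselblatt, {\it Introduction to the Modern Theory of Dynamical Systems}, Cambridge University Press (1995).

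[{\bf KM}] I. D. Kan and N. G. Moshchevitin, {\it Approximations to two real numbers}, arXiv:0910.2428.

[{\bf Ko}] R. Ko\l odziej, {\it The antibilliard outside a polygon}, Bull. Polish Acad. Sci. Math. {\bf 37} (1989), 163--168.

[{\bf L}] L. Li, {\it On Moser's boundedness problem of dual billiards}, Ergodic Theory Dynam. Systems {\bf 29} (2009), 613--635.

[{\bf M}] J. Moser, {\it Is the solar system stable?}, Math. Intelligencer {\bf 1} (1978), 65--71.

[{\bf S1}] R. E. Schwartz, {\it Outer Billiards on Kites}, Annals of Math. Studies {\bf 171} (2009).

[{\bf S2}] R. E. Schwartz, {\it Outer billiards on the Penrose kite: compactification and renormalization}, arXiv:1102.4635.

[{\bf S3}] R. E. Schwartz, {\it Outer billiards and the pinwheel map}, arXiv:1004.3025.

[{\bf S4}] R. E. Schwartz, {\it Unbounded orbits in the plaid model}, arXiv:1507.03284.

[{\bf S5}] R. E. Schwartz, {\it The plaid model and outer billiards on kites}, arXiv:1511.09091.

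[{\bf So}] A. Sorrentino, {\it Unbounded orbits in $C^1$-generic centrally symmetric strictly convex outer billiards}, arXiv:2610.06418.

[{\bf S\'os}] V. T. S\'os, {\it On the distribution mod $1$ of the sequence $n\alpha$}, Ann. Univ. Sci. Budapest. E\"otv\"os Sect. Math. {\bf 1} (1958), 127--134.

[{\bf VS}] F. Vivaldi and A. Shaidenko, {\it Global stability of a class of discontinuous dual billiards}, Comm. Math. Phys. {\bf 110} (1987), 625--640.

\endgroup
\end{document}
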